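# Soliton resolution for the Korteweg–de Vries equation on a star graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the long-time behavior of solutions of arbitrary size of the Korteweg–de Vries equation on a star graph with finitely many half-lines, balanced or not. The vertex conditions are of $\delta$-type, with the first derivatives coupled through a strict contraction. We prove that every solution with data in $H^3$ is global and bounded in $H^3$. In the supremum norm it approaches the sum of a stationary solution and of solitons that leave the vertex. The stationary solution is either zero or a profile of tail or bump type.

**Key words.** Korteweg–de Vries equation, star graph, soliton resolution, tail, bump, $\delta$-type interaction, Weyl function.

## 1. Introduction

Waves in a network of thin channels are commonly modeled by an evolution equation on a metric graph, with coupling conditions at the vertices. The basic piece of a network is a star graph, in which several half-lines meet at one vertex. For a nonlinear dispersive model the main question is what becomes of an arbitrary wave. Part of it may stay trapped at the vertex, and part may leave as solitons. One wants to know whether anything else can survive.

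For the Korteweg–de Vries (KdV) equation on the line, with decaying data, inverse scattering shows that only solitons survive [11, 12]. A vertex obstructs this method. The boundary values on each edge are unknown, the energy is neither conserved nor monotone, and the coupling is in general incompatible with the Lax pair.

The theory on star graphs has been mostly local, either in time or near a special solution. Mugnolo, Noja and Seifert [19] classified the couplings for which the Airy operator generates a unitary group or a contraction semigroup. On an unbalanced graph no unitary group exists. They also studied solitary waves [20]. Local well-posedness is treated in [3, 5, 7], and stability of solitons on a half-line in [8]. Angulo and Cavalcante [2, 3] constructed stationary tails and bumps for a $\delta$-type coupling and studied their instability.

The closest work on large solutions is that of Cavalcante and De Nitti [6]. On a $\mathcal Y$-junction they prove global existence in $L^2$ and decay along a sequence of times in certain sublinear windows. Near the vertex their result needs an algebraic condition on the coupling.

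We consider
$$\partial_tu_e=\partial_x^3u_e-\omega_e\partial_xu_e+2u_e\partial_xu_e,\qquad \omega_e\ge0,\quad e\in\mathbf E=\mathbf E_-\cup\mathbf E_+ .\tag{1.1}$$
Here $\mathbf E_-$ and $\mathbf E_+$ are finite sets of copies of $(-\infty,0)$ and $(0,\infty)$. Other positive dispersion coefficients and other nonzero nonlinear coefficients reduce to these by rescaling on each edge. The solitons of (1.1) are
$$Q_c\big(x-(\omega_e-c)t\big),\qquad Q_c(x)=\tfrac{3c}2\operatorname{sech}^2\big(\tfrac{\sqrt c}2x\big),\quad c>0 .$$

Our main result, Theorem 3.2, states that every $H^3$ solution satisfies
$$u_e(x,t)=\phi_e(x)+\sum_jQ_{c_{e,j}}\big(x-x_{e,j}(t)\big)+o(1)\qquad\text{as }t\to\infty,$$
uniformly in $x$, where $(\phi_e)$ is stationary. There is no assumption of smallness, weighted decay, symmetry or genericity, and the convergence holds along all times. We know of no earlier result of this kind for KdV on a graph.

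The central step is an estimate at the vertex (Theorem 4.1). The coupling dissipates one trace on each edge in $L^2(dt)$. We transfer this information to the other traces by means of higher conservation laws [18] and a Riccati identity. The estimates close at the level of $H^3$ with a gain of a power. The Riccati quantity is a half-line relative of the conserved quantities of Killip and Vişan [16]. The evolution of the Weyl function on a half-line has been studied by Sakhnovich [22].

Far from the vertex we study limits of translates, as Martel and Merle do in [17]. We show that these limits are reflectionless. This step is inspired by the theorems of Breimesser–Pearson [4] and Remling [21]; see Kotani [14] for a version for a KdV flow. We then separate the solitons with a monotonicity formula for pairs of eigenfunctions, similar in spirit to that of Tao [24].

The strict contraction is essential to our proof. We do not treat the limiting case $\|B\|=1$ in (2.2) below. That case contains the conservative coupling of [2] and the junctions that transmit solitons exactly.

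The paper is organized as follows. Section 2 introduces the vertex conditions and the identities we need. Section 3 lists the stationary solutions and states the main theorem. Section 4 proves the uniform bounds, and Section 5 the convergence near the vertex. Section 6 treats the far field and completes the proof. The Appendix collects the spectral facts that we quote and proves local existence.

**Notation.** We write $\mathcal G$ for the graph and put $\sigma_e=\pm1$ for $e\in\mathbf E_\pm$. The space $H^k(\mathcal G)$ is the direct sum of the real spaces $H^k$ of the edges. Given weights $\nu_e>0$, we set $\|u\|^2=\sum\nu_e\int_eu_e^2$, with inner product $\langle\cdot,\cdot\rangle$. For vectors indexed by edges, $|A|^2=\sum\nu_eA_e^2$. A dot denotes the time derivative of a trace at $x=0$.

## 2. Preliminaries

### 2.1. Vertex conditions and the Cauchy problem

Fix $\nu_e>0$, $\rho_e\ne0$ and $\tau_e\in\mathbb R$ with $\tau_e^2\le\omega_e$. For $u\in H^3(\mathcal G)$ put
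$$A_e=u_e'(0)-\sigma_e\tau_eu_e(0),\qquad A_\pm=(A_e)_{e\in\mathbf E_\pm}.$$
Let $B:\mathbb R^{\mathbf E_-}\to\mathbb R^{\mathbf E_+}$ be linear, with $\|B\|<1$ for the weighted norms. We denote by $\mathcal D$ the set of $u\in H^3(\mathcal G)$ such that
$$u_e(0)=\rho_ea\quad\text{for some }a\in\mathbb R\text{ and all }e,\tag{2.1}$$
$$A_+=BA_-,\tag{2.2}$$
$$\sum_e\sigma_e\nu_e\rho_e\Big[u_e''(0)-\sigma_e\tau_eA_e-\tfrac12(\omega_e+\tau_e^2)u_e(0)+\tfrac23u_e(0)^2\Big]=0.\tag{2.3}$$

A *solution* on $[0,T]$ is a function in $L^\infty(0,T;H^3)\cap W^{1,\infty}(0,T;L^2)$ that takes values in $\mathcal D$ and satisfies (1.1). Integration by parts and (2.1)–(2.3) give, with $\delta=(1-\|B\|^2)/2$,
$$\frac d{dt}\|u\|^2=\sum_e\sigma_e\nu_eA_e^2\le-\delta|A|^2.\tag{2.4}$$

**Remark 2.1.** 1) Take $\nu_e=\rho_e=1$, $\omega_e=\omega$ and $\tau_e=Z/2$. Then (2.1) is continuity at the vertex, and (2.3) is linear on a balanced graph. For two half-lines, $B=1$ gives exactly the $\delta$-type conditions of [2], and $|B|<1$ is their damped version. On an unbalanced graph, (2.3) contains a quadratic term, as in [1].

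2) In [6] the equations are $\partial_tU_e+\partial_x^3U_e+\gamma_eU_e\partial_xU_e=0$, with coupling constants $\alpha_1=1,\alpha_2,\alpha_3,\beta_2,\beta_3$. For $\gamma_e\neq0$ put $u_e(x,t)=\frac12\gamma_eU_e(-x,t)$. Their coupling becomes (2.1)–(2.3) with $\omega_e=\tau_e=0$, $\nu_e=4/\gamma_e^2$, $\rho_e=\gamma_e/(2\alpha_e)$ and $\|B\|^2=\beta_2^2+\beta_3^2$. Their balance condition on the $\gamma_e$ cancels the quadratic term in (2.3).

The following proposition is proved in the Appendix.

**Proposition 2.2.** *For $u_0\in\mathcal D$ there is a unique solution on some interval $[0,T]$ with $u(0)=u_0$. Its traces $a$ and $A$ belong to $H^1(0,T)$. The time $T$ and the bounds for $u,a,A$ depend only on a bound for $\|u_0\|_{H^3}$. Moreover, in the sense of distributions in $t$,*
$$\frac d{dt}\|u_t\|^2=\sum_e\sigma_e\nu_e\big(\dot A_e^2+\tfrac23u_e\dot u_e^2\big)\Big|_{x=0}+2\sum_e\nu_e\int_e\partial_xu_e\,(\partial_tu_e)^2\,dx.\tag{2.5}$$

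### 2.2. Three local identities

We drop the index $e$ and write
$$p=u_x,\qquad z=u_t,\qquad w=-u_{xx}+\omega u-u^2,\qquad J=2uw+p^2-\omega u^2+\tfrac23u^3 .$$
Then
$$w_x=-z,\qquad J_x=-2uz,\qquad p_x=\omega u-u^2-w,\qquad z_x=p_t.\tag{2.6}$$

**Lemma 2.3.** *The following identities hold:*
$$\partial_t\big(p^2+\omega u^2-\tfrac23u^3\big)+\partial_x\big(w^2-2pz\big)=0,\tag{2.7}$$
$$\partial_t\big(w^2+\tfrac23up^2+\tfrac23\omega u^3-\tfrac49u^4\big)+\partial_x\big(z^2+2wp_t+\omega w^2-\tfrac23wJ-\tfrac43upz\big)=0,\tag{2.8}$$
$$2pz^2=\partial_x\big(\tfrac23uz^2+R\big)+\partial_tS,\tag{2.9}$$
*where*
$$R=\tfrac43w(up_t-pz)+\tfrac23w^3-\tfrac19J^2-\tfrac49u^2pz,\qquad S=\tfrac23uw^2+\tfrac29u^2p^2+\tfrac29\omega u^4-\tfrac4{27}u^5 .$$
*For a solution they may be integrated over an edge and a time interval.*

*Proof.* Identity (2.7) is immediate. From (2.6) we obtain
$$\begin{aligned}
\partial_x(z^2+2wp_t+\omega w^2)&=-4uwz-\partial_tw^2,\\
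\partial_x(wJ+2upz)&=-6uwz+\partial_t\big(up^2+\omega u^3-\tfrac23u^4\big),\\
\partial_x\big(uwp_t-wpz+\tfrac12uz^2+\tfrac12w^3\big)&=\tfrac32pz^2-u^2wz-\partial_t\big(\tfrac12uw^2\big),\\
\partial_x(J^2+4u^2pz)&=-12u^2wz+\partial_t\big(2u^2p^2+2\omega u^4-\tfrac43u^5\big).
\end{aligned}$$
The first two lines give (2.8), and the last two give (2.9).

To justify the integration, mollify $u$ in time and form $p,z,w,J$ from the mollified function. The first two relations in (2.6) acquire errors $f$ and $2uf$. Here $f\to0$ in $L^\infty_tH^1_x$, because $u$ is continuous in $H^2$. The resulting error terms tend to zero; those containing $p_t=z_x$ are first integrated by parts in $x$. The boundary terms converge because $\dot a,\dot A\in L^2$. ∎

### 2.3. The Weyl function of an edge

Here and in Sections 5 and 6 we work on one edge. If $e\in\mathbf E_-$, we replace $u_e(x,t)$ by $u_e(-x,-t)$, which solves the same equation. Thus $x>0$, and time runs toward either $+\infty$ or $-\infty$. After changing the sign of $A$ on reflected edges, we have $u_x=\tau u+A$ at $x=0$.

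Let $L(t)=-\partial_x^2-\frac13u(\cdot,t)$, with the Dirichlet condition at $0$. For $E=-\kappa^2$ with $\operatorname{Re}\kappa>0$, put
$$\lambda=4\kappa^2-\omega,\qquad\Omega=\kappa\lambda,\qquad b=\tfrac23u+\lambda .$$
Equation (1.1) is the compatibility condition of the Lax system
$$-\psi_{xx}-\tfrac13u\psi=E\psi,\qquad\psi_t=b\psi_x-\tfrac13u_x\psi.\tag{2.10}$$
For every solution of (2.10), the quantity $\mathcal I=\operatorname{Im}(\bar\psi\psi_x)$ satisfies
$$\mathcal I_x=-\operatorname{Im}E\,|\psi|^2,\qquad\mathcal I_t=\operatorname{Im}E\,\Big(4|\psi_x|^2+\big(\tfrac23u+8\operatorname{Re}E+\omega\big)|\psi|^2\Big).\tag{2.11}$$

The Weyl function $m(x,t,E)$ is the logarithmic derivative of the solution of the first equation that is square integrable at $+\infty$. We set
$$r=m+\kappa,\qquad\eta=bm-\tfrac13u_x+\Omega=br-\tfrac13u_x-\tfrac23\kappa u .$$
At $x=0$ this gives
$$r=r_*(u)+\frac{\eta+A/3}b,\qquad\text{where }\ r_*(s)=\frac{(2\kappa+\tau)s}{2s+3\lambda}.\tag{2.12}$$

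**Lemma 2.4.** *Let $\kappa>0$ and $\kappa^2\ge\omega+\sup|u|$. Then $\|r\|_{L^q}\le\|u\|_{L^q}/\kappa$ for $q=2,\infty$, and*
$$r_t=\eta_x,\qquad br_t+\eta^2-2\Omega\eta=\tfrac19J+\tfrac13\lambda w.\tag{2.13}$$
*Moreover, the function*
$$\mathcal F=\int_0^\infty\big(\tfrac19u^2-\lambda r^2\big)dx+\Big(-\tfrac23ur+\tfrac23\int_0^ur_*(s)\,ds\Big)\Big|_{x=0}$$
*satisfies*
$$\frac{d\mathcal F}{dt}=\Big(\eta^2-\frac{2\dot u}{3b}\big(\eta+\tfrac13A\big)\Big)\Big|_{x=0}.\tag{2.14}$$

*Proof.* The Riccati equation $r_x=2\kappa r-r^2-\frac13u$ can be written as
$$r(x)=\int_x^\infty e^{-2\kappa(y-x)}\big(\tfrac13u+r^2\big)dy .$$
This is a contraction on $\{|r|\le\kappa/2\}$, and it gives the bounds.

Both $r_t$ and $\eta_x$ are $L^2$ solutions of $f_x=2(\kappa-r)f-\frac13u_t$. The homogeneous solutions grow, so $r_t=\eta_x$. Substituting the Riccati equation into $b\eta_x$ gives
$$b\eta_x+(\eta-\Omega)^2=\tfrac19u_x^2+b^2\big(\kappa^2-\tfrac13u\big)-\tfrac13bu_{xx}=\Omega^2+\tfrac19J+\tfrac13\lambda w ,$$
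which proves (2.13).

The Riccati equation also gives $\partial_tr^2=\partial_x(\frac13w+2\kappa\eta-r_t)$. Hence
$$\frac d{dt}\int_0^\infty\big(\tfrac19u^2-\lambda r^2\big)dx=\tfrac19J+\tfrac13\lambda w+2\Omega\eta-\lambda\dot r=\eta^2+\tfrac23u\dot r,$$
with all traces taken at $x=0$. Now use (2.12). ∎

The identity $r_t=\eta_x$ says that (2.10) preserves the solution decaying at $+\infty$. By analytic continuation this holds for all $E\notin[0,\infty)$. For that solution and nonreal $E$,
$$\partial_x\log\psi=-\kappa+r,\qquad\partial_t\log\psi=-\Omega+\eta.\tag{2.15}$$

## 3. Stationary solutions and the main result

Put $P_e(s)=(\tau_e^2-\omega_e)s^2+\frac23s^3$.

**Proposition 3.1.** *A nonzero stationary solution in $\mathcal D$ exists if and only if there is $a\ne0$ with $\rho_ea=\frac32(\omega_e-\tau_e^2)$ for all $e$. It is then unique, and is given by*
$$\phi_e(x)=\frac{3\omega_e}2\operatorname{sech}^2\Big(\frac{\sqrt{\omega_e}}2|x|-\tanh^{-1}\frac{\tau_e}{\sqrt{\omega_e}}\Big).\tag{3.1}$$

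*Proof.* A stationary solution has $w=J=0$ on every edge, and $A=0$ by (2.4). Hence $P_e(\rho_ea)=0$ for all $e$. The Cauchy data of each $\phi_e$ are now determined by $a$, which gives either zero or (3.1). Conversely, (3.1) satisfies (2.1), $A=0$ and $J=0$, and these imply (2.3). ∎

In the setting of Remark 2.1(1), with $Z^2<4\omega$, these are the tails ($Z<0$) and bumps ($Z>0$) of [2]. They exist on every star graph and for every $B$.

**Theorem 3.2.** *Let $u_0\in\mathcal D$. The solution with datum $u_0$ is global, and $\sup_{t\ge0}\|u(t)\|_{H^3}<\infty$. There are a stationary solution $\Phi=(\phi_e)$ and, on each edge, an at most countable and possibly empty family of numbers $c_{e,j}>0$ and functions $x_{e,j}(t)$, with the following properties.*

1. *For every edge and every $\varepsilon>0$,*
$$\limsup_{t\to\infty}\Big\|u_e(t)-\phi_e-\sum_{j:\ c_{e,j}>\varepsilon}Q_{c_{e,j}}\big(\cdot-x_{e,j}(t)\big)\Big\|_{L^\infty(e)}\le\tfrac32\varepsilon .$$
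2. *As $t\to\infty$,*
$$\sigma_ex_{e,j}(t)\to+\infty,\qquad \frac{x_{e,j}(t)}t\to\omega_e-c_{e,j},\qquad|x_{e,j}(t)-x_{e,k}(t)|\to\infty\quad(j\ne k).$$
3. *$\|\Phi\|^2+6\sum_{e,j}\nu_ec_{e,j}^{3/2}\le\|u_0\|^2$.*

By item 3, the sum in item 1 is finite. If $\varepsilon=\varepsilon(t)$ tends to zero slowly enough, the remainder tends to zero in $L^\infty(\mathcal G)$.

**Remark 3.3.** 1) By item 2, $c_{e,j}\ge\omega_e$ on $\mathbf E_-$ and $c_{e,j}\le\omega_e$ on $\mathbf E_+$. In particular, an edge in $\mathbf E_-$ with $\omega_e>0$ carries finitely many solitons.

2) Suppose that the profile (3.1) exists. Every datum of smaller $L^2$ norm gives a solution that tends to zero on bounded sets. Such data are obtained by subtracting from the profile an arbitrarily small nonnegative function supported inside an edge. Hence the tails and bumps are nonlinearly unstable for all the couplings considered here.

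3) On the $\mathcal Y$-junction of [6], with $\beta_2^2+\beta_3^2<1$ and $\gamma_1\neq0$, every $H^3$ solution tends to zero uniformly on each region $|x|=o(t)$. No further algebraic condition is needed.

## 4. Uniform bounds and dissipation at the vertex

**Theorem 4.1.** *For $u_0\in\mathcal D$ the solution is global, and*
$$\sup_{t\ge0}\|u(t)\|_{H^3}^2+\sum_e\int_0^\infty\big(A_e^2+\dot A_e^2+\dot u_e^2+w_e^2+P_e(u_e)^2\big)\Big|_{x=0}dt\le C,$$
*where $C$ depends only on $\|u_0\|_{H^3}$ and on the parameters.*

*Proof.* Let the solution exist on $[0,T]$. Write $|f|_T$ for the $L^2(0,T)$ norm of a trace, and define $\Lambda\ge1$ by
$$\Lambda^6=1+\sup_{[0,T]}\|u(t)\|_{H^3}^2+\sum_e|\dot A_e|_T^2 .$$
The implicit constants below do not depend on $T$. By (2.4) and interpolation,
$$\|u\|+|A_e|_T\lesssim1,\qquad\|u\|_{H^j}\lesssim\Lambda^j,\qquad\|\partial_x^ju\|_{L^\infty}\lesssim\Lambda^{j+1/2}\quad(j=0,1,2).$$
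In Steps 1–3 we fix an edge, reflected if necessary, and put $Y=|\dot u|_T$. This number is finite by Proposition 2.2.

*Step 1: the trace of $w$.* The flux in (2.7) at $x=0$ is $w^2-2A\dot u-\tau\frac d{dt}u^2$. Therefore
$$|w|_T^2\lesssim\Lambda^2+Y.\tag{4.1}$$

*Step 2: the trace of $J$.* Apply Lemma 2.4 with $\kappa=C_0\Lambda^{1/4}$, where $C_0$ is a large constant. Then $b$ and $\lambda$ are comparable to $\Lambda^{1/2}$, and
$$\Omega\lesssim\Lambda^{3/4},\qquad|r|+|r_*|\lesssim\Lambda^{1/4},\qquad|\mathcal F|\lesssim\Lambda^{3/4}.$$
Integrating (2.14) and using Young's inequality, we get
$$|\eta|_T^2\lesssim\Lambda^{3/4}+\Lambda^{-1}Y^2.\tag{4.2}$$

At $x=0$ we have $J-P(u)=2uw+A^2+2\tau uA$. Hence
$$|J-P(u)|_T\lesssim\Lambda^{1/2}|w|_T+\Lambda^{3/2}.$$
Multiply the second identity in (2.13) by $P(u)$ and integrate in time. Regard $bP$ as a function of $u$, and note that $|P|+|(bP)'|\lesssim\Lambda^{3/2}$. By (2.12),
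$$\int bP\,\dot r\,dt=\Big[bPr-\int_0^u(bP)'r_*\,ds\Big]-\int\frac{(bP)'}b\,\dot u\,\big(\eta+\tfrac13A\big)dt .$$
The absolute value of the right side is $\lesssim\Lambda^{9/4}+\Lambda Y(|\eta|_T+1)$. We bound $\int|P|\eta^2$ by $C\Lambda^{3/2}|\eta|_T^2$, and the remaining terms by Young's inequality. This gives
$$|P(u)|_T^2\lesssim\Lambda^3+\Lambda^{1/2}Y^2+\Lambda^{3/2}|\eta|_T^2+\Lambda|w|_T^2 .$$
With (4.1) and (4.2) we conclude that
$$|P(u)|_T+|J|_T\lesssim\Lambda^{3/2}+\Lambda^{1/4}Y.\tag{4.3}$$

*Step 3: the trace of $u_t$.* The integral of the density in (2.8) is $O(\Lambda^4)$. The flux at $x=0$ is
$$\dot u^2+w\big(2\dot A+2\tau\dot u+\omega w-\tfrac23J\big)-\tfrac43uA\dot u-\tfrac49\tau\tfrac d{dt}u^3 .$$
By (4.1) and (4.3),
$$Y^2\lesssim\Lambda^4+(\Lambda+Y^{1/2})(\Lambda^3+\Lambda^{1/4}Y).$$
Young's inequality gives $Y\lesssim\Lambda^2$. Thus, on every edge,
$$|\dot u|_T\lesssim\Lambda^2,\qquad|w|_T\lesssim\Lambda,\qquad|P(u)|_T+|J|_T\lesssim\Lambda^{9/4}.\tag{4.4}$$

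*Step 4: closing the estimate.* Return to the original orientation and insert (2.9) into (2.5). The terms $\frac23u_e\dot u_e^2$ cancel, and we obtain
$$\frac d{dt}\Big(\|u_t\|^2-\sum_e\nu_e\int_eS_e\,dx\Big)=\sum_e\sigma_e\nu_e\big(\dot A_e^2-R_e|_{x=0}\big)\le-\delta|\dot A|^2-\sum_e\sigma_e\nu_eR_e|_{x=0}.$$
At the vertex,
$$R=\tfrac43w(u\dot A-A\dot u)+\tfrac23w^3-\tfrac19J^2-\tfrac49u^2A\dot u-\tfrac19\sigma\tau\tfrac d{dt}u^4 .$$
By (4.4), the integral of each term over any subinterval of $[0,T]$ is $O(\Lambda^{9/2})$. Also $\int_eS_e\,dx=O(\Lambda^{9/2})$, and the equation gives $\|u\|_{H^3}\lesssim\|u_t\|+\Lambda^{3/2}$.

We integrate from a time near $0$, where Proposition 2.2 bounds the solution. The result is $\Lambda^6\lesssim\Lambda^{9/2}$. So $\Lambda$ is bounded independently of $T$, and the theorem follows from Proposition 2.2 and (4.4). ∎

## 5. Convergence near the vertex

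**Proposition 5.1.** *There is a stationary solution $\Phi$ such that $u(t)\to\Phi$ uniformly on bounded subsets of $\mathcal G$.*

*Proof.* The solution is bounded in $H^3$ and Lipschitz in time with values in $L^2$. Hence its traces up to order two are uniformly continuous. By Theorem 4.1, $A\to0$ and $P_e(\rho_ea(t))\to0$ for all $e$. Since $a$ is bounded and continuous, it converges to a common zero of the polynomials $P_e(\rho_e\,\cdot)$. By Proposition 3.1 there is a stationary solution $\Phi$ with $u_e(0,t)\to\phi_e(0)$.

Fix an edge and a large $\kappa>0$. The function $\mathcal F$ is bounded, and $\dot u,A\in L^2(dt)$. So (2.14) shows that $\eta(0,\cdot)\in L^2(dt)$, and then that $\mathcal F$ converges. The trace of $\eta$ is uniformly continuous, so it tends to zero. By (2.12),
$$r(0,t)\to r_*(\phi(0)).$$

For the stationary solution we have $\eta_x=r_t=0$, hence $\eta=0$. Its function $r$ therefore equals $r_*(\phi(0))$ at $x=0$. Consequently, every locally uniform limit of $u(t)$ has the same Weyl function as $\phi$ for all large $\kappa$. It equals $\phi$ by the Borg–Marchenko theorem, fact (F1) of the Appendix. ∎

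**Proposition 5.2.** *On each edge the negative eigenvalues of $L(t)$ converge. That is, there are a set $\Sigma$, discrete in $(-\infty,0)$, and integers $N(E)\ge1$, $E\in\Sigma$, with the following property. If a compact interval $I\subset(-\infty,0)$ has no endpoint in $\Sigma$, then for large $|t|$ it contains exactly $\sum_{E\in\Sigma\cap I}N(E)$ eigenvalues of $L(t)$.*

*Proof.* Let $D(t,\kappa)$ be the determinant in (F3), and let $M(t)=\int_0^\infty u^2dx$. For each large real $\kappa$, we have shown that $\mathcal F$, $r(0,t)$ and $u(0,t)$ converge. By (7.1) and Proposition 5.1,
$$\log D(t,\kappa)+\frac{M(t)}{18\Omega}\quad\text{converges.}$$

The functions $D(t,\cdot)$ form a normal family in $\operatorname{Re}\kappa>0$, and no limit vanishes identically. Let $(D_1,M_1)$ and $(D_2,M_2)$ be two limit points of $(D(t,\cdot),M(t))$. By analytic continuation,
$$D_1=D_2\exp\frac{M_2-M_1}{18\Omega}\qquad\text{wherever }\Omega\ne0 .$$
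If $\omega>0$, then $M_1=M_2$, since otherwise $D_1/D_2$ would have an essential singularity at $\kappa=\sqrt\omega/2$. If $\omega=0$, then $\Omega$ has no zero in the half-plane. In both cases $D_1$ and $D_2$ have the same zeros, with the same multiplicities. Hurwitz's theorem finishes the proof. ∎

## 6. Limits far from the vertex

Fix an edge. A *profile* is a locally uniform limit
$$v(x,s)=\lim_{n\to\infty}u(x_n+x,t_n+s),\qquad x_n\to\infty,\quad|t_n|\to\infty .$$
By Theorem 4.1, every such sequence $(x_n,t_n)$ has a subsequence that defines a profile. A profile solves (1.1) on the line and is bounded in $H^3(\mathbb R)$. By its eigenvalues we mean the negative eigenvalues of $-\partial_x^2-\frac13v$. They are simple and independent of $s$, and the normalized eigenfunctions can be chosen to solve (2.10). We write $g_v(x,E)$ for the diagonal Green function of this operator at a given time.

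### 6.1. Profiles are reflectionless

**Proposition 6.1.** *For every profile, every time and every $x$, we have $\arg g_v(x,E+i0)=\pi/2$ for almost every $E>0$.*

*Proof.* Translates of profiles are profiles, so we may take $x=s=0$. Let $U$ be an upper half-disc whose diameter $I$ is compactly contained in $(0,\infty)$. We may shrink $U$ about its center and pass to subsequences.

*Step 1: two solutions of the Lax system.* Since $u(0,t)\to\phi(0)\ge0$, there is $t_0$ such that
$$\tfrac23u(0,t)+8\operatorname{Re}E+\omega>0\qquad\text{for }E\in U,\ |t|\ge|t_0| .$$
We consider only such times. By (2.11), $\mathcal I$ is strictly decreasing in $x$, and at $x=0$ it is strictly increasing in $t$.

Let $\tilde\psi^s$ be a solution of (2.10) with logarithmic derivative $-i$ at $(0,s)$. It has $\mathcal I<0$ for all $x\ge0$ and $t\le s$. On a reflected edge take $\tilde\psi=\tilde\psi^{t_0}$. On the other edges, let $s\to+\infty$ along a subsequence and apply Montel's theorem to the logarithmic derivatives at $(0,t_0)$. The limiting solution has $\mathcal I\le0$, and hence $\mathcal I<0$ by strict monotonicity.

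In both cases we obtain a solution $\tilde\psi$, analytic in $E\in U$, for which $\tilde m=\tilde\psi_x/\tilde\psi$ has negative imaginary part everywhere. Let $\psi$ be the solution decaying at $+\infty$, for which $\operatorname{Im}m>0$. Normalize both to equal $1$ at $(0,t_0)$, and let $m_0,\tilde m_0$ be their logarithmic derivatives there.

We claim that the following function of the boundary values is locally integrable on $I$:
$$K=\log\Big(1+\frac{|m_0-\tilde m_0|}{\min\{\operatorname{Im}m_0,\,|\operatorname{Im}\tilde m_0|\}}\Big).$$
By (F4), $\log^+|m_0-\tilde m_0|$ is locally integrable. Put
$$H(t)=\frac{|m(0,t)+i|^2}{\operatorname{Im}m(0,t)}\ \ge\ \max\Big\{4,\frac1{\operatorname{Im}m(0,t)}\Big\}.$$
By (F2), $\int_I\log H(t)\,dE\le C$ uniformly in $t$. This controls $\operatorname{Im}m_0$.

For real $E$ the transfer matrices of (2.10) lie in $SL_2(\mathbb R)$. Hence the logarithmic derivative $\tilde m_0^s$ of $\tilde\psi^s$ at $(0,t_0)$ satisfies
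$$\frac{|m_0-\tilde m_0^s|^2}{\operatorname{Im}m_0\,|\operatorname{Im}\tilde m_0^s|}=H(s),\qquad\text{and so}\qquad\frac1{|\operatorname{Im}\tilde m_0^s|}\le H(t_0)H(s).$$
Thus $\int_I\log^+(1/|\operatorname{Im}\tilde m_0^s|)\,dE\le C$, and (F5) proves the claim. After shrinking $U$, we may assume $K\in L^1(I)$.

*Step 2: growth of the quotient.* Let $\psi_n,\tilde\psi_n$ be the values of the two solutions at $(x_n,t_n)$. Put
$$h_n=\frac{\tilde\psi_n}{\psi_n},\qquad g_n=\frac1{(\tilde m-m)(x_n,t_n)}=\frac{\psi_n\tilde\psi_n}{\tilde m_0-m_0},\qquad\ell_n=x_n+|t_n| .$$
The second expression for $g_n$ follows from the constancy of the Wronskian. We have $\operatorname{Im}g_n>0$, and $g_n\to g_v(0,\cdot)$ in $U$ by (F1).

Fix $E\in U$. By (F1), $m$ stays in a compact subset of the upper half-plane. Since $\mathcal I=|\psi|^2\operatorname{Im}m$ decreases in $x$, we get $|\psi(y)/\psi(x)|\le C$ for $y\ge x$. The Riccati equation gives
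$$r(x)=\frac13\int_x^\infty e^{-\kappa(y-x)}\frac{\psi(y)}{\psi(x)}u(y)\,dy .$$
So $r$ and $\eta$ are bounded in $L^2_x$, uniformly in $t$.

Average the second identity in (2.15) over $0<x<X$, and use the first identity to return to $x=0$. This gives
$$\log\psi(0,t)=-\Omega(t-t_0)+O\big(X+|t|X^{-1/2}\big)$$
for every $X\ge1$. Another use of (2.15) yields $\log\psi_n=-\kappa x_n-\Omega t_n+o(\ell_n)$. Define
$$\log h_n=\log g_n+\log(\tilde m_0-m_0)-2\log\psi_n .$$
Then, after shrinking $U$ once more,
$$\log h_n=2\kappa x_n+2\Omega t_n+o(\ell_n),\qquad|\log h_n|\le\frac{C\ell_n}{\operatorname{Im}E}.\tag{6.1}$$
The first statement is pointwise in $U$. The second is uniform. It follows from (2.15) and the growth bound in (F4), applied to $m$, $\log g_n$ and $\log(\tilde m_0-m_0)$.

*Step 3: boundary values of the quotient.* There are entire functions $\theta_n,\varphi_n$, real on $\mathbb R$, such that
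$$\psi_n=\theta_n+m_0\varphi_n,\qquad\tilde\psi_n=\theta_n+\tilde m_0\varphi_n .$$
On $I$ we have $|\psi_n|\ge|\varphi_n|\operatorname{Im}m_0$ and $|\tilde\psi_n|\ge|\varphi_n||\operatorname{Im}\tilde m_0|$. Therefore $\big|\log|h_n|\big|\le K$ almost everywhere on $I$.

The inverse transfer matrix expresses $1/\psi_n$ and $1/\tilde\psi_n$ in the same form, in terms of $m(x_n,t_n)$ and $\tilde m(x_n,t_n)$. By (F4), $\log|h_n|$ is thus the Poisson integral of its boundary values in $U$. Consequently,
$$\Gamma_n(E)=\log h_n(E)-\frac1{i\pi}\int_I\frac{\log|h_n(\xi)|}{\xi-E}\,d\xi$$
has real part tending to zero on $I$. It extends by reflection to the whole disc.

By (6.1), $|\Gamma_n|\le C\ell_n/|\operatorname{Im}E|$. The mean value inequality for $|\Gamma_n|^{1/2}$ shows that $\Gamma_n/\ell_n$ is locally bounded in the disc. We may assume that $(x_n,t_n)/\ell_n\to(x_*,t_*)\ne(0,0)$. Then $\Gamma_n/\ell_n$ converges locally uniformly in the disc to
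$$\Gamma(E)=2ik\big((4k^2+\omega)t_*-x_*\big),\qquad k=\sqrt E .$$

This function is not constant. Take a point of $I$ at which $\Gamma'\ne0$. On a smaller half-disc $U'$ about that point, with diameter $I'$, one of the following holds for all large $n$, with some $c>0$:
$$\operatorname{Re}\Gamma_n\le-c\,\ell_n\operatorname{Im}E\qquad\text{or}\qquad\operatorname{Re}\Gamma_n\ge c\,\ell_n\operatorname{Im}E .$$

Assume the first, and let
$$\Theta(E)=\exp\Big(-\frac1{i\pi}\int_I\frac{K(\xi)}{\xi-E}\,d\xi\Big).$$
Then $|\Theta h_n|\le e^{-c\ell_n\operatorname{Im}E}$ in $U'$. So every positive power of $\Theta h_n$ is bounded in $H^\infty(U')$ and tends to zero in $U'$. Its boundary values therefore tend to zero weak-$*$. Since $|\Theta|=e^{-K}$ on $I$, we obtain
$$h_n^j\rightharpoonup0\qquad(j\ge1)\tag{6.2}$$
on every measurable subset of $I'$ on which $K$ is bounded.

*Step 4: the argument of $g_n$.* On $I$ write $\tilde\psi_n=\alpha\psi_n+\beta\bar\psi_n$, where
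$$\alpha=\frac{\tilde m_0-\bar m_0}{m_0-\bar m_0},\qquad\beta=\frac{m_0-\tilde m_0}{m_0-\bar m_0}.$$
Put $q=\alpha/\beta$ and $\zeta_n=\bar\psi_n/\psi_n$. Then $|\beta|\ge\frac12$ and $1-|q|^2\ge4e^{-2K}$. Moreover,
$$\zeta_n=\frac{h_n}\beta-q,\qquad g_n=\frac{i|\psi_n|^2}{2\operatorname{Im}m_0}\,(1+q\bar\zeta_n).$$
By (6.2), $\zeta_n^j\rightharpoonup(-q)^j$ on the sets where $K$ is bounded. Summing the power series of the logarithm gives
$$\log(1+\bar q\zeta_n)\rightharpoonup\log(1-|q|^2),$$
which is real. Hence $\arg g_n\rightharpoonup\pi/2$ on these sets.

If the second alternative holds in Step 3, then (6.2) holds for $1/h_n$. The same computation applies with $\psi$ and $\tilde\psi$ interchanged.

Finally, the bounded harmonic functions $\arg g_n$ converge in $U$ to $\arg g_v(0,\cdot)$. Their boundary values therefore converge weak-$*$. This proves the proposition. ∎

### 6.2. Profiles are solitons

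For $E\in\Sigma$ and large $|t|$, let $\Pi_E(t)$ be the spectral projection of $L(t)$ for the $N(E)$ eigenvalues near $E$. Let $\mu_E(x,t)$ be the diagonal of its kernel. Let $\mu_E^\phi$ be the square of the normalized Dirichlet eigenfunction of $-\partial_x^2-\frac13\phi$ with eigenvalue $E$, or zero if there is none.

**Lemma 6.2.** *Every eigenvalue of a profile belongs to $\Sigma$. Let $F\subset\Sigma$ be finite and let $|t_n|\to\infty$. Along a subsequence there are finitely many profiles $v^j$, taken at points $(y_n^j,t_n)$ with $|y_n^j-y_n^k|\to\infty$ for $j\neq k$, such that*
$$\Big\|\mu_E(\cdot,t_n+s)-\mu_E^\phi-\sum_j\psi_E^j(\cdot-y_n^j,s)^2\Big\|_{L^1(0,\infty)}\to0\qquad(E\in F,\ s\in\mathbb R).\tag{6.3}$$
*Here $\psi_E^j$ is the normalized eigenfunction of $v^j$ with eigenvalue $E$, or zero if there is none. Any profile along this subsequence that has an eigenvalue in $F$ is taken at bounded distance from one of the $y_n^j$.*

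*Proof.* Translate an eigenfunction of a profile to $y_n$ and cut it off near $0$. This gives approximate eigenfunctions of $L(t_n+s)$. By Proposition 5.2 the eigenvalue belongs to $\Sigma$, and the translates are asymptotically in the range of $\Pi_E(t_n+s)$. The same holds for a Dirichlet eigenfunction of $\phi$, by Proposition 5.1.

Functions coming from mutually diverging points are asymptotically orthonormal. So there are at most $N(E)$ of them for each $E$. Choose the subsequence and a family of mutually diverging profiles, each with an eigenvalue in $F$, so that the family is as large as possible.

Suppose that for some $E\in F$ we have found fewer than $N(E)$ functions, counting the one from $\phi$. Then there are unit vectors $f_n$ in the range of $\Pi_E(t_n)$ that are orthogonal to all of them. The $f_n$ are bounded in $H^2$, and $(L(t_n)-E)f_n\to0$. Hence
$$|E|-o(1)\le\tfrac13\int uf_n^2\,dx\le C\|f_n\|_{L^\infty}.$$

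Recenter at points where $|f_n|$ is bounded below, and pass to a limit. We obtain an eigenfunction with eigenvalue $E$, either of $\phi$ or of a profile. By orthogonality and simplicity, the new points diverge from $0$ and from all the $y_n^j$. This contradicts maximality.

So there are exactly $N(E)$ functions. They persist for every $s$, and they asymptotically span the range of $\Pi_E(t_n+s)$. This gives (6.3). The last assertion follows from the same count. ∎

**Lemma 6.3.** *A profile has at most one eigenvalue.*

*Proof.* Let $\psi$ and $\varphi$ be normalized eigenfunctions of a profile $v$, with eigenvalues $E<E'$. By (2.10),
$$\partial_s\psi^2+\partial_x\Big(4\psi_x^2+\big(\tfrac23v+8E+\omega\big)\psi^2\Big)=0,$$
and similarly for $\varphi$. The Wronskian $W=\psi\varphi_x-\varphi\psi_x$ satisfies $W_x=(E-E')\psi\varphi$. Hence
$$\frac d{ds}\iint_{x<y}\psi(x)^2\varphi(y)^2\,dx\,dy=\int\Big(4W(\psi\varphi)_x+8(E'-E)\psi^2\varphi^2\Big)dx=12(E'-E)\int\psi^2\varphi^2dx>0.\tag{6.4}$$

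Now fix $E<E'$ in $\Sigma$, and consider
$$\mathcal M(t)=\iint_{x<y}\mu_E(x,t)\,\mu_{E'}(y,t)\,dx\,dy .$$
This function is bounded. It is uniformly continuous, because $u$ is Lipschitz in $L^2$.

Apply Lemma 6.2 with $F=\{E,E'\}$. The potential $\phi$ has at most one negative Dirichlet eigenvalue, since it is zero or part of a soliton. Two different profiles, or a profile and $\phi$, contribute $0$ or $1$ to the limit of $\mathcal M(t_n+s)$, according to their order. A profile with both eigenvalues contributes the integral in (6.4). Thus the limit of $\mathcal M(t_n+s)$ is strictly increasing in $s$ if some $v^j$ has both eigenvalues. Otherwise it is a constant integer.

We claim that $\mathcal M$ converges as $|t|\to\infty$. If not, choose $c_0<c_1$ strictly between its lower and upper limits, with $c_1\notin\mathbb Z$. There are intervals $[t_n,t_n']$, with $|t_n|\to\infty$, such that
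$$\mathcal M(t_n)=c_1,\qquad\mathcal M(t_n')=c_0,\qquad\mathcal M\le c_1\ \text{ on }[t_n,t_n'] .$$
By uniform continuity, $t_n'-t_n\ge s_0>0$. Along a subsequence, the limit of $\mathcal M(t_n+s)$ takes the noninteger value $c_1$ at $s=0$. It is therefore strictly increasing, which contradicts $\mathcal M(t_n+s_0)\le c_1$.

So $\mathcal M$ converges, and every limit of $\mathcal M(t_n+s)$ is constant. By the last assertion of Lemma 6.2, no profile has both $E$ and $E'$ as eigenvalues. ∎

**Proposition 6.4.** *Every profile is zero or a soliton $Q_c(x-y-(\omega-c)s)$. In the second case its eigenvalue is $-c/4$, and the square of its normalized eigenfunction is $v/(6\sqrt c)$.*

*Proof.* Fix a time. If there is no eigenvalue, then $\arg g_v=0$ on $(-\infty,0)$. By Proposition 6.1 and (F4), $2\kappa g_v=1$. The expansion in (F1) gives $v=0$.

Otherwise let $E_1=-\kappa_1^2$ be the only eigenvalue, with normalized eigenfunction $\psi$. The function $g_v(x,\cdot)$ is positive below $E_1$ and increasing on $(E_1,0)$. So on the negative axis its argument is $\pi$ on an interval $(E_1,E_1+\gamma(x))$ and $0$ elsewhere. By Proposition 6.1 and (F4),
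$$2\kappa\,g_v(x,-\kappa^2)=1+\frac{\gamma(x)}{\kappa^2-\kappa_1^2}.$$
The expansion in (F1) gives $\gamma=v/6$. The residue at $E_1$ gives $\gamma=2\kappa_1\psi^2$. Therefore
$$v=12\kappa_1\psi^2,\qquad\psi''=\kappa_1^2\psi-4\kappa_1\psi^3 .$$
It follows that $v$ is a translate of $Q_c$ with $c=4\kappa_1^2$. Equation (1.1) determines its speed. ∎

### 6.3. Proof of Theorem 3.2

Global existence and the $H^3$ bound are given by Theorem 4.1, and $\Phi$ by Proposition 5.1.

Fix an edge. For $E\in\Sigma$ put
$$c=-4E,\qquad n_E=N(E)-\int\mu_E^\phi\,dx .$$
For $1\le i\le n_E$ and large $|t|$, define $x_{E,i}(t)$ by
$$\int_0^{x_{E,i}(t)}\mu_E(x,t)\,dx=\int\mu_E^\phi\,dx+i-\tfrac12 .$$
The density $\mu_E$ is positive almost everywhere, so this defines a continuous function of $t$.

Let $|t_n|\to\infty$. By Lemma 6.2 and Proposition 6.4, along a subsequence there are exactly $n_E$ soliton profiles with parameter $c$. Recenter them so that they are $Q_c(x-(\omega-c)s)$, and order their positions $y_n^i$. Then (6.3) gives
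$$x_{E,i}(t_n+s)-y_n^i\to(\omega-c)s\qquad\text{for every }s .$$
The sequence $t_n$ was arbitrary. Hence, as $|t|\to\infty$:

- $x_{E,i}(t)\to\infty$, and the centers with the same $E$ move apart;
- $u(x_{E,i}(t)+\cdot,t)\to Q_c$ locally uniformly;
- $x_{E,i}(t+1)-x_{E,i}(t)\to\omega-c$, and so $x_{E,i}(t)/t\to\omega-c$.

Centers with different $E$ move apart because their speeds differ. Relabeling the pairs $(E,i)$ and undoing the reflection gives item 2. Item 3 follows from (2.4), the separation of the centers, and $\int Q_c^2=6c^{3/2}$.

For item 1, evaluate the remainder at arbitrary points $(y_n,t_n)$ with $|t_n|\to\infty$, and pass to a subsequence. If $y_n$ is bounded, the remainder tends to zero by Proposition 5.1. It also tends to zero if $y_n$ stays at bounded distance from a center with $c>\varepsilon$.

In the remaining case, $\phi$ and the finite sum of solitons tend to zero at $y_n$. By Proposition 6.4 and the last assertion of Lemma 6.2, the profile at $(y_n,t_n)$ is zero or a soliton with $c\le\varepsilon$. Its size is at most $\frac32\varepsilon$. ∎

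## 7. Appendix

### 7.1. Facts from spectral theory and function theory

Let $V$ be real, bounded and continuous. In the text, $V=-u/3$.

**(F1) Weyl theory** (see [25]). For nonreal $E$, the Weyl function of $-\partial_x^2+V$ on a half-line depends continuously on $V$ under bounded, locally uniform convergence. For fixed $E$ with $\operatorname{Im}E>0$ and a fixed bound on $V$, it stays in a compact subset of the upper half-plane. The Weyl function determines $V$ (Borg–Marchenko).

Suppose that $V_n\to V$ boundedly and locally uniformly on $\mathbb R$. Suppose that $\psi_n$ solves the equation with potential $V_n$ on $[-x_n,0]$, where $x_n\to\infty$, and that $\operatorname{Im}(\psi_n'/\psi_n)(-x_n)<0$. Then $(\psi_n'/\psi_n)(0)$ tends to the logarithmic derivative $m_-$ of the solution decaying at $-\infty$, because the Weyl discs shrink to a point.

On the line, the diagonal Green function is $g=1/(m_--m)$, and
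$$2\kappa g(x,-\kappa^2)=1-\frac{V(x)}{2\kappa^2}+o(\kappa^{-2})\qquad\text{as }\kappa\to+\infty .$$

**(F2) The sum rule** ([9]; [15, (1.27)–(1.28)]). If $V\in L^2(0,\infty)$, then the integrand below is nonnegative and
$$\frac1\pi\int_0^\infty\log\frac{|m(k^2+i0)+ik|^2}{4k\operatorname{Im}m(k^2+i0)}\;k^2\,dk\le\frac18\int_0^\infty V^2dx .$$

**(F3) The regularized determinant** (see [23]). Let $V\in L^2(0,\infty)$, and let $L_0$ be the free Dirichlet operator. The function
$$D(\kappa)=\det{}_2\big(1+V(L_0+\kappa^2)^{-1}\big)$$
is analytic in $\operatorname{Re}\kappa>0$ and locally bounded in terms of $\|V\|_{L^2}$. It depends continuously on $V\in L^2$. Its zeros are simple and correspond exactly to the negative eigenvalues $-\kappa^2$. For large real $\kappa$,
$$2\kappa\log D=r(0)-\int_0^\infty r^2dx+\int_0^\infty Ve^{-2\kappa x}dx.\tag{7.1}$$
Indeed, for compactly supported $V$, the Jost–Pais formula identifies the unregularized determinant with the Jost function $\exp(-\int r)$. The trace removed by the regularization is $\frac1{2\kappa}\int V(1-e^{-2\kappa x})\,dx$. Integrating the Riccati equation gives (7.1), and the general case follows by continuity.

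**(F4) Functions with values in a half-plane** (see [10]). Let $f$ be analytic in a half-disc, with values in a half-plane. Then $f\in H^q$ for $q<1$, so $f$ belongs to the Smirnov class. On a smaller concentric half-disc, $|f(E)|\le C/\operatorname{Im}E$, where $C$ depends only on the half-plane and on a bound for $f$ at one fixed point.

The Smirnov class is an algebra containing the bounded analytic functions. If both $f$ and $1/f$ belong to it, then $\log|f|$ is the Poisson integral of its boundary values. An analytic self-map of the upper half-plane is determined, up to a positive factor, by its boundary argument.

**(F5) Semicontinuity** (compare [15, Section 5]). Let $f_j\to f$ locally uniformly in a half-disc with diameter $I$. Suppose that $\operatorname{Im}f_j>0$ and $\int_I\log^+(1/\operatorname{Im}f_j)\le C$. Then $\log^+(1/\operatorname{Im}f)\in L^1_{\rm loc}(I)$.

To see this, note that $\operatorname{Im}f_j$ dominates the Poisson integral of its boundary values. Near a compact interval $I'\subset I$, Jensen's inequality then gives
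$$\log^+\frac1{\operatorname{Im}f_j(\xi+iy)}\le C+C\int_I\frac y{(\xi-\xi')^2+y^2}\log^+\frac1{\operatorname{Im}f_j(\xi')}\,d\xi' .$$
Integrate over $\xi\in I'$, let $j\to\infty$, and apply Fatou's lemma as $y\to0$.

### 7.2. Proof of Proposition 2.2

Write $\mathcal Au=u'''-\omega u'+(u^2)'$. For $s\in H^2(\mathcal G)$, write $\mathcal A_sd=d'''-\omega d'+(sd)'$. Consider $d\in H^3(\mathcal G)$ satisfying (2.1), (2.2) and
$$\sum_e\sigma_e\nu_e\rho_e\Big[d_e''-\sigma_e\tau_eA_e-\tfrac12(\omega_e+\tau_e^2)d_e+\tfrac23s_ed_e\Big]_{x=0}=k,\tag{7.2}$$
where $a$ and $A$ now denote the traces of $d$. If $u,v\in\mathcal D$, then $d=u-v$ has these properties with $s=u+v$ and $k=0$, and $\mathcal Au-\mathcal Av=\mathcal A_sd$.

*Step 1: a weighted inequality.* Integration by parts gives
$$2\langle\mathcal A_sd,d\rangle=\sum_e\sigma_e\nu_e\big(A_e^2+\tfrac13s_ed_e^2\big)\Big|_{x=0}-2ak+\sum_e\nu_e\int_es_e'd_e^2\,dx.\tag{7.3}$$
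Following Kato [13], we repeat the computation with the weight $\vartheta(x)=2-\tanh x$. The vertex terms in (7.3) are doubled. The new terms are $-3\sum\nu_e\int|\vartheta'|(d_e')^2$ and terms bounded by $C(|a||A|+a^2+\|d\|^2)$. For every $\varepsilon>0$,
$$a^2\le\varepsilon\sum_e\nu_e\int_e|\vartheta'|(d_e')^2dx+C_\varepsilon\|d\|^2 .$$
Hence, with $C$ depending only on $\|s\|_{H^2}$,
$$2\langle\vartheta\mathcal A_sd,d\rangle+\delta(|A|^2+a^2)\le C(\|d\|^2+k^2).\tag{7.4}$$

*Step 2: the linear resolvent problem.* For small $h>0$, any solution of $d-h\mathcal A_sd=f$ with these vertex conditions satisfies
$$\|d\|+h\|d\|_{H^3}\le C\big(\|f\|+h^{1/2}|k|\big).\tag{7.5}$$
This follows from (7.4) and interpolation.

For $s=0$, the equation $\xi^3-\omega_e\xi=1/h$ has one root with positive real part and two with negative real part. So the $H^3$ solutions on the edges contain $|\mathbf E_-|+2|\mathbf E_+|$ free constants. This is also the number of vertex conditions, and uniqueness therefore implies existence. The method of continuity extends existence to every $s$.

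*Step 3: one implicit time step.* Given $v\in\mathcal D$, we seek $u=v+hz\in\mathcal D$ with $z=\mathcal Au$. This amounts to
$$z-h\mathcal A_{2v}z=\mathcal Av+h^2(z^2)',$$
together with (2.1), (2.2) and (7.2) for $z$, where $s=2v$ and $k=-\frac23h\sum\sigma_e\nu_e\rho_ez_e(0)^2$.

On a ball for the norm $\|z\|+h\|z\|_{H^3}$, we have $\|z\|_{L^\infty}\lesssim h^{-1/6}$ and $\|z'\|\lesssim h^{-1/3}$. By (7.5), the problem is a contraction for small $h$. Both the admissible size of $h$ and a bound for $\|u\|_{H^3}$ depend only on $\|v\|_{H^3}$.

*Step 4: passage to the limit.* Define $u^j=u^{j-1}+h\mathcal Au^j$ with $u^0=u_0$. Since $\langle\mathcal Au,u\rangle\le0$ on $\mathcal D$, the norms $\|u^j\|$ do not increase. Applying (7.4) to $u^j-u^{j-1}$ gives
$$\|\vartheta^{1/2}\mathcal Au^j\|\le(1+Ch)\|\vartheta^{1/2}\mathcal Au^{j-1}\| ,$$
with $C$ depending on the $H^2$ norms of $u^j$ and $u^{j-1}$. By interpolation, $\|u\|$ and $\|\mathcal Au\|$ control $\|u\|_{H^3}$. So the $u^j$ stay bounded in $H^3$ for $jh\le T$, where $T$ depends only on a bound for $\|u_0\|_{H^3}$.

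As $h\to0$, a subsequence of the piecewise linear interpolants converges locally uniformly, together with two space derivatives, to a solution. Uniqueness follows from (7.4) and Gronwall's inequality.

Finally take $d=(u(t+h)-u(t))/h$. Integrating (7.4) in time bounds $\dot a$ and $\dot A$ in $L^2(0,T)$. Letting $h\to0$ in (7.3) gives (2.5). ∎

## References

[1] K. Ammari, E. Crépeau, Feedback stabilization and boundary controllability of the Korteweg–de Vries equation on a star-shaped network, *SIAM J. Control Optim.* 56 (2018).

[2] J. Angulo Pava, M. Cavalcante, Linear instability of stationary solutions for the Korteweg–de Vries equation on a star graph, arXiv:2006.12571; see also *Nonlinearity* 34 (2021), 3373–3410.

[3] J. Angulo Pava, M. Cavalcante, Dynamics of the Korteweg–de Vries equation on a balanced metric graph, *Bull. Braz. Math. Soc.* 56 (2025).

[4] S. V. Breimesser, D. B. Pearson, Asymptotic value distribution for solutions of the Schrödinger equation, *Math. Phys. Anal. Geom.* 3 (2000).

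[5] M. Cavalcante, The Korteweg–de Vries equation on a metric star graph, *Z. Angew. Math. Phys.* 69 (2018).

[6] M. Cavalcante, N. De Nitti, Dynamics of solutions to the Korteweg–de Vries equation on a $\mathcal Y$-junction, arXiv:2611.01856.

[7] M. Cavalcante, J. Marques, The Korteweg–de Vries equation on general star graphs, arXiv:2502.07967.

[8] M. Cavalcante, C. Muñoz, Stability of KdV solitons on the half-line, *Rev. Mat. Iberoam.* 35 (2019).

[9] P. Deift, R. Killip, On the absolutely continuous spectrum of one-dimensional Schrödinger operators with square summable potentials, *Comm. Math. Phys.* 203 (1999).

[10] P. L. Duren, *Theory of $H^p$ Spaces*, Academic Press, 1970.

[11] W. Eckhaus, P. Schuur, The emergence of solitons of the Korteweg–de Vries equation from arbitrary initial conditions, *Math. Methods Appl. Sci.* 5 (1983).

[12] K. Grunert, G. Teschl, Long-time asymptotics for the Korteweg–de Vries equation via nonlinear steepest descent, *Math. Phys. Anal. Geom.* 12 (2009).

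[13] T. Kato, On the Cauchy problem for the (generalized) Korteweg–de Vries equation, *Adv. Math. Suppl. Stud.* 8 (1983).

[14] S. Kotani, On limit set of KdV flow: an extension of Remling theorem, arXiv:1304.6785.

[15] R. Killip, B. Simon, Sum rules and spectral measures of Schrödinger operators with $L^2$ potentials, *Ann. of Math.* 170 (2009); arXiv:math/0608767.

[16] R. Killip, M. Vişan, KdV is well-posed in $H^{-1}$, *Ann. of Math.* 190 (2019).

[17] Y. Martel, F. Merle, Asymptotic stability of solitons for subcritical generalized KdV equations, *Arch. Ration. Mech. Anal.* 157 (2001).

[18] R. M. Miura, C. S. Gardner, M. D. Kruskal, Korteweg–de Vries equation and generalizations. II, *J. Math. Phys.* 9 (1968).

[19] D. Mugnolo, D. Noja, C. Seifert, Airy-type evolution equations on star graphs, *Anal. PDE* 11 (2018).

[20] D. Mugnolo, D. Noja, C. Seifert, On solitary waves for the Korteweg–de Vries equation on metric star graphs, arXiv:2402.08368.

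[21] C. Remling, The absolutely continuous spectrum of one-dimensional Schrödinger operators, *Math. Phys. Anal. Geom.* 10 (2007).

[22] A. Sakhnovich, KdV equation in the quarter-plane: evolution of the Weyl functions and unbounded solutions, arXiv:1107.1982.

[23] B. Simon, *Trace Ideals and Their Applications*, 2nd ed., American Mathematical Society, 2005.

[24] T. Tao, Two remarks on the generalised Korteweg–de Vries equation, *Discrete Contin. Dyn. Syst.* 18 (2007).

[25] G. Teschl, *Mathematical Methods in Quantum Mechanics*, 2nd ed., American Mathematical Society, 2014.
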